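\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{para}[thm]{}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Qp}{\overline{\mathbb{Q}}_p}
\newcommand{\Zp}{\overline{\mathbb{Z}}_p}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\cO}{\mathcal{O}}
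\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\km}{\mathfrak{m}}
\newcommand{\kn}{\mathfrak{n}}
\newcommand{\kp}{\mathfrak{p}}
\newcommand{\kq}{\mathfrak{q}}
\newcommand{\ka}{\mathfrak{a}}
\newcommand{\kb}{\mathfrak{b}}
\newcommand{\ps}{\mathrm{ps}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title[Potential pro-modularity]{Potential pro-modularity of totally odd two-dimensional Galois representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a totally real field and $p$ any prime. We prove that every irreducible, totally odd, finitely ramified two-dimensional $p$-adic representation of $\Gal(\overline F/F)$ becomes pro-modular over a finite totally real extension. Nothing is assumed at the places above $p$, and the residual representation may be reducible or even trivial. A single extension works for all representations with a given reduction and a given set of ramified places. This extends Pan's theorem on the Fontaine-Mazur conjecture, in $p$-adic and potential form, to representations which need not be de Rham, over all totally real fields and at all primes.
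\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We start from the two-dimensional case of the conjecture of Fontaine and Mazur \cite{FM95}, stated together with its $p$-adic companion (cf. \cite{Eme14}).

\begin{conj}\label{conj}
Let $p$ be a prime, $F$ a totally real field and
\[\rho:\Gal(\overline F/F)\to\GL_2(\Qp)\]
a continuous, irreducible, totally odd representation, unramified outside a finite set of places.
\begin{enumerate}
\item $\rho$ is pro-modular, i.e. it comes from a point of the big Hecke algebra of Hilbert modular forms of some tame level (Definition \ref{promod}).
\item If $\rho$ is de Rham at the places above $p$, then a twist of $\rho$ comes from a classical Hilbert eigenform.
\end{enumerate}
\end{conj}

The residually reducible case was opened by Skinner and Wiles \cite{SW99}, who treated ordinary representations. The main theorem of Pan \cite{Pan22} is part (2) for $F=\Q$, $p$ odd, distinct Hodge-Tate weights and $\bar\rho$ reducible, with one exception at $p=3$. He also treats abelian fields in which $p$ splits completely. Zhang \cite{Zha24b} removed the exception, and the case $F=\Q$, $p=2$ is the subject of the preprint \cite{OAI26a}. Over general totally real fields, Thorne \cite{Tho26} proved potential modularity of ordinary, potentially crystalline representations of weight two. Dotto and Thorne \cite{DT26} proved modularity of many ordinary residually reducible representations for odd $p$.

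In the non-ordinary case Pan deduces (2) from pro-modularity by a classicality theorem, so it is natural to drop the de Rham hypothesis and ask for (1). Under the Taylor-Wiles hypothesis, results are due to B\"ockle and Emerton \cite{Boc01,Eme11} over $\Q$, to Gee and Newton \cite{GN22} and Pan when $p$ splits completely, and to Breuil, Herzig, Hu, Morra and Schraen \cite{BHHMS23} when $p$ is unramified and $\bar\rho$ is generic at $p$. In the residually reducible case, Zhang \cite{Zha24a,Zha24b} proved potential pro-modularity for odd $p$ and abelian fields in which $p$ splits completely. For $F=\Q$ see also \cite{Zha25} and, when $p=2$, \cite{OAI26b}.

Our main result has no hypothesis on $F$, on $p$, on $\bar\rho$, or on the restrictions of $\rho$ to the decomposition groups above $p$.

\begin{thm}\label{main}
Let $p$ be a prime, $F$ a totally real field, $S$ a finite set of finite places containing those above $p$, and $\bar\rho:G_{F,S}\to\GL_2(\overline\F_p)$ a continuous semi-simple representation. There exist a finite totally real Galois extension $F'/F$ and an ideal $\kn$ of $O_{F'}$ prime to $p$ with the following property. If
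\[\rho:G_{F,S}\to\GL_2(\Qp)\]
is continuous, irreducible and totally odd, with semi-simplified reduction $\bar\rho$, then $\rho|_{G_{F'}}$ is pro-modular of tame level $\kn$.
\end{thm}

We also obtain a big $R=\T$ theorem in a neighbourhood of $\rho$. We call $\rho$ \emph{strongly irreducible} if its restriction to every open subgroup is absolutely irreducible.

\begin{thm}\label{RT}
Let $\rho$ be as in Conjecture \ref{conj} and strongly irreducible. There exist a finite totally real extension $F'/F$, a finite set $S'$ of places of $F'$ and a tame level $\kn$ such that $\rho|_{G_{F'}}$ defines a prime $\kp$ of the pseudo-deformation ring $R^{\ps}_{F',S'}$, and the surjection
\[(R^{\ps}_{F',S'})_\kp\to\T(\kn)_\kp\]
has nilpotent kernel.
\end{thm}

\begin{rem}
Without a hypothesis at $p$ the conclusion has to be $p$-adic. On the other hand one expects $F'=F$, and we do not prove this. Our field $F'$ is highly ramified above $p$, and in this respect the known results over $\Q$ are stronger. We also prove no classicality theorem; see \cite{Jia26} for recent work on that step.
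\end{rem}

Here is an outline of the proof. We use Thorne's idea of \emph{modularity by close approximation} \cite{Tho26}. After a base change, $\rho$ is congruent modulo a high power $p^N$ to a representation $\rho'$ coming from a modular abelian variety. Taylor-Wiles primes and Hensel's lemma embed a ball of the patched deformation space, containing both points, into a product of local deformation spaces and a polydisc. The radius of this ball does not depend on the base change. When no condition is imposed at $p$, two further problems appear.
\begin{enumerate}
\item The patched Hecke algebra must be shown to have the dimension of that product.
\item A point of the patched Hecke algebra which is unramified at the Taylor-Wiles primes must be shown to come from the original level.
\end{enumerate}
Pan solves the corresponding problems with the $p$-adic Langlands correspondence for $\GL_2(\Q_p)$, which is not available over $F'$. For the first problem we prove a version of the infinite fern of Gouv\^ea and Mazur \cite{GM98} which allows critical refinements. We then show, by taking traces, that the diamond operators are analytically independent. For the second we patch no module at all. A point of the patched Hecke algebra yields, through $q$-expansions, a Katz modular form modulo $p^m$. Using both eigenvalues of Frobenius at each Taylor-Wiles prime, we arrange that this form has the original level.

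Section \ref{prelim} contains the definitions and the commutative algebra, and section \ref{local} constructs families of local representations. The lower bound for the dimension of the Hecke algebra is in section \ref{fern}. The patching argument is carried out in section \ref{patch}, and the abelian varieties are constructed in section \ref{av}. Both theorems are deduced in section \ref{final}.

\subsection*{Notation}
We fix a prime $p$ and an isomorphism $\Qp\cong\mathbb C$. We let $E\subset\Qp$ be a finite extension of $\Q_p$, with ring of integers $\cO$, uniformizer $\varpi$ and residue field $\F$. The symbol $\cO'$ denotes the ring of integers of a finite extension of $E$. We write $C_\cO$ for the category of complete Noetherian local $\cO$-algebras with residue field $\F$, and $\ell$ for length over $\cO$. For a homomorphism $x:R\to\cO$, we write $R_x$ for the localization at $\ker x$.

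For a number field $F$, we write $S_p$ for the set of places above $p$ and $G_v$ for a decomposition group at $v$. We write $N(v)$ for the norm of $v$ and $\Frob_v$ for a geometric Frobenius element, which corresponds to a uniformizer $\varpi_v$. The group $G_{F,S}$ is the Galois group of the maximal extension unramified outside $S$ and infinity. The cyclotomic character $\varepsilon$ has Hodge-Tate weight $-1$.

Let $F$ be totally real and $\pi$ a regular algebraic cuspidal automorphic representation of $\GL_2(\A_F)$. Its Galois representation $\rho_\pi$ is normalized so that $\tr\rho_\pi(\Frob_w)$ is the eigenvalue of $T_w$. Thus $\det\rho_\pi=\varepsilon^{-1}$ if $\pi$ has trivial central character. We use local-global compatibility freely \cite{Car86,Tay89,Ski09}.

\section{Some preliminaries}\label{prelim}

\subsection{Hecke algebras and pro-modularity}

\begin{para}
Let $F$ be totally real, $S\supseteq S_p$ finite and $\bar\rho:G_{F,S}\to\GL_2(\F)$ continuous. Let $R^{\ps}_{F,S}\in C_\cO$ be the universal deformation ring of the pair $(\tr\bar\rho,\det\bar\rho)$, in the sense of Chenevier's determinants \cite{Che14}. It is topologically generated by traces and determinants.
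\end{para}

\begin{defn}\label{promod}
Let $\kn$ be an ideal supported on $S\setminus S_p$. The Hecke algebra $\T(\kn)$ is the image of $R^{\ps}_{F,S}$ in $\prod_\pi\Zp$. Here $\pi$ runs over the regular algebraic cuspidal representations whose prime-to-$p$ conductor divides $\kn$ and for which $\bar\rho_\pi^{\mathrm{ss}}\cong\bar\rho^{\mathrm{ss}}$. A representation $\rho$ of $G_{F,S}$ with this reduction is \emph{pro-modular of tame level $\kn$} if the associated map $R^{\ps}_{F,S}\to\Zp$ factors through $\T(\kn)$.
\end{defn}

This notion does not change when $E$ or $S$ is enlarged.

\begin{lem}\label{twist}
Let $\theta:G_F\to1+p^2\cO'$ be a continuous character. If $\rho$ is pro-modular of tame level $\kn$, so is $\rho\otimes\theta$.
\end{lem}

\begin{proof}
The image $\Gamma$ of $\theta$ is torsion-free, so $\theta$ is unramified outside $p$. Twisting by the tautological character gives a map $R^{\ps}_{F,S}\to\T(\kn)[[\Gamma]]$. The points $(\pi,\nu)$, with $\nu$ a character of $\Gamma$ of finite order, separate the elements of the target. Such a point pulls back to $\pi\otimes\nu$. Hence the map factors through $\T(\kn)$, and we specialize it at $(\rho,\theta)$.
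\end{proof}

\subsection{Limits of local rings}

\begin{para}\label{limit}
As in \cite{Sch18} and \cite{Pan22}, we fix a non-principal ultrafilter $\mathfrak F$ on the positive integers. The words \emph{almost all} and \emph{limit} refer to $\mathfrak F$.

Let $A_n\in C_\cO$ be topologically generated by a bounded number of elements. For each $j$ there are only finitely many possibilities for $A_n/\km^j$. We put
\[A_\infty=\varprojlim_j\prod\nolimits_{\mathfrak F}A_n/\km^j .\]
This ring lies in $C_\cO$, and $A_\infty/\km^j\cong A_n/\km^j$ for almost all $n$. Every sequence of elements of the $A_n$ has a limit in $A_\infty$. The limits of the given generators generate $A_\infty$ topologically. The construction is functorial and preserves surjections. A continuous homomorphism from $A_\infty$ to a finite ring is the limit of homomorphisms from the $A_n$, defined for almost all $n$.
\end{para}

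\subsection{Small balls}

The next lemma is a relative form of the application of Hensel's lemma in \cite[\S2.2]{Tho26}. The constant in it does not depend on the number of variables.

\begin{para}\label{close}
Let $P\to R$ be a morphism in $C_\cO$ and $x:R\to\cO$ a homomorphism. Let $I\subset R$ and $I_P\subset P$ be the kernels of $x$. Assume that
\begin{equation}\label{cot}
\varpi^cI\subseteq I_PR+I^2
\end{equation}
for some $c\ge0$. An $\cO$-algebra homomorphism from $P$ or $R$ to a $p$-adically complete flat $\cO$-algebra is called \emph{close} if it is congruent to $x$ modulo $\varpi^{2c+1}$.
\end{para}

\begin{lem}\label{ball}
Let $J\subset R$ be an ideal, and let $x':R\to\cO$ and $y:R\to\cO'$ be close. Assume the following.
\begin{enumerate}
\item $x'(J)=0$, the ring $P_{x'}$ is regular, and $\dim(R/J)_{x'}\ge\dim P_{x'}$.
\item There is a close homomorphism from $P$ to a domain $\cD$ through which the maps $x',y:P\to\cO'$ both factor.
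\end{enumerate}
Then $y(J)=0$.
\end{lem}

\begin{proof}
Choose generators $z_i$ of $I_P$ and $u_j$ of $I$. Let $P'$ and $R'$ be the maximal $\cO$-flat quotients of
\[P[[Z_i]]/(z_i-\varpi^{2c}Z_i)\quad\text{and}\quad R[[Z_i,U_j]]/(z_i-\varpi^{2c}Z_i,\ u_j-\varpi^cU_j).\]
Close homomorphisms extend uniquely to continuous homomorphisms on these rings. By \eqref{cot} we can write $\varpi^cu_j=\sum a_{ji}z_i+\sum b_{jkl}u_ku_l$. Hence in $R'$ we have
\[U_j=\sum a_{ji}Z_i+\sum b_{jkl}U_kU_l .\]
So the maximal ideal of $R'$ is generated by $\varpi$ and the $Z_i$, and $P'\to R'$ is surjective.

The rings $R_{x'}$ and $R'_{x'}$ have the same completion. Indeed, take any lift of $x'$ to an Artinian local $E$-algebra with residue field $E$. It sends $z_i/\varpi^{2c}$ and $u_j/\varpi^c$ to topologically nilpotent elements, so it extends uniquely to $R'$. The same holds for $P$ and $P'$.

Let $\ka$ be the kernel of $P'\to R'/JR'$. By (1), the ring $(P'/\ka)_{x'}$ is a quotient of full dimension of a regular local ring. Hence $s\ka=0$ for some $s\in P'$ with $x'(s)\neq0$. The image of $s$ in $\cD$ is non-zero, so $\ka$ maps to zero in $\cD$. Therefore $y(\ka)=0$. As $\ka$ surjects onto $JR'$, we get $y(J)=0$.
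\end{proof}

\section{Families of local representations}\label{local}

The following proposition provides the domain $\cD$ of Lemma \ref{ball}.

\begin{prop}\label{family}
Let $e\ge4$ and $N\ge e+2$. Let $S=S_p\sqcup\Sigma$ be a finite set of finite places of a number field $F$. For $v\in S$, let $r_v^0,r_v^1:G_v\to\GL_2(\cO')$ be continuous representations with determinant $\varepsilon^{-1}$ which are trivial modulo $p^N$. For $v\in\Sigma$, assume that both are ramified, with unipotent inertia.

Then there are a $p$-adically complete flat $\cO'$-domain $\cD$, an element $X\in\cD$, homomorphisms $s_0,s_1:\cD\to\cO'$ and continuous representations $r_v:G_v\to\GL_2(\cD)$ with the following properties. Each $r_v$ has determinant $\varepsilon^{-1}$ and is trivial modulo $p^e$. For $i=0,1$ we have $s_i(X)=i$ and $s_i\circ r_v=r_v^i$.
\end{prop}

\begin{proof}
Let $v\mid p$. Since $\varepsilon\equiv1\bmod p^N$ on $G_v$, the group of $p$-power roots of unity in $F_v$ has order $p^s$ with $s\ge N$. By Demu\v{s}kin's theorem \cite[3.9.11, 7.5.11]{NSW08}, the maximal pro-$p$ quotient of $G_v$ has $2h=[F_v:\Q_p]+2$ generators and the single relation
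\[x_1^{p^s}[x_1,x_2]\cdots[x_{2h-1},x_{2h}]=1 .\]
Note that $h\ge4$.

Let $Y_j=\smat{a_j}{b_j}{c_j}{-a_j}$ be matrices of formal variables, and substitute $x_j=\exp(p^eY_j)$. The terms of degree $k$ in the Campbell-Hausdorff series have denominators dividing $p^{k-1}$. So the logarithm of the left side of the relation is a matrix of trace zero congruent to
\[p^{2e}\sum_j[Y_{2j-1},Y_{2j}]\pmod{p^{2e+2}}.\]
Divide its diagonal entry by $p^{2e}$ and its two off-diagonal entries by $2p^{2e}$. We get three power series over $\cO'$. Modulo $p$ they are
\begin{equation}\label{quadrics}
\langle b,c\rangle,\quad\langle a,b\rangle,\quad\langle c,a\rangle ,
\end{equation}
where $\langle\ ,\ \rangle$ is the standard symplectic form in $2h$ variables.

Over any field, the forms \eqref{quadrics} have independent differentials wherever the vectors $a,b,c$ are linearly independent. The dependent triples form a variety of dimension $4h+2\le6h-5$. Hence \eqref{quadrics} defines a complete intersection which is smooth in codimension one, and so geometrically normal.

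Let $B$ be the power series ring over $\cO'$ in the variables for all $v\mid p$, modulo all of these series. Its special fibre is a completed local ring of a product of the varieties just described. So the special fibre is a normal local domain, and a complete intersection of the expected dimension. It follows that $B$ is flat over $\cO'$. Let $\cD$ be the $p$-adic completion of $B[X]$. It is a domain, because its special fibre is one.

Put $\varepsilon^{1/2}=\exp(\frac12\log\varepsilon)$ on $G_v$. For $v\mid p$ we define $r_v$ by requiring that $r_v\otimes\varepsilon^{1/2}$ send $x_j$ to $\exp(p^eY_j)$. We define $s_i$ by $X\mapsto i$ and
\[Y_j\mapsto p^{-e}\log\big((r_v^i\otimes\varepsilon^{1/2})(x_j)\big)\in pM_2(\cO').\]

Now let $v\in\Sigma$. The representation $r_v^i$ is an extension of $\nu\varepsilon^{-1}$ by $\nu$ with $\nu^2=1$, and the congruence forces $\nu=1$. Thus
\[r_v^i=g_i\smat{1}{\beta_i}{0}{\varepsilon^{-1}}g_i^{-1},\qquad g_i\in\SL_2(\cO'),\quad\beta_i\equiv0\bmod p^N .\]
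As $\SL_2(\cO')$ is generated by elementary matrices, there is $g\in\SL_2(\cO'[X])$ with $g(i)=g_i$. We define $r_v$ by the same formula, using $g$ and $(1-X)\beta_0+X\beta_1$.
\end{proof}

\section{A lower bound on the dimension of the Hecke algebra}\label{fern}

\subsection{Statement}

\begin{para}\label{T0}
Let $F$ be totally real of even degree $d$. Let $S=S_p\sqcup\Sigma$, and fix $\bar\rho:G_{F,S}\to\GL_2(\F)$. Let $K^p$ be the tame level which is the Iwahori subgroup at the places of $\Sigma$ and is $\GL_2(O_{F_w})$ elsewhere. Let $\Pi$ be the set of cuspidal $\pi$ of parallel weight two, with trivial central character, non-zero $K^p$-fixed vectors and $\bar\rho_\pi^{\mathrm{ss}}\cong\bar\rho^{\mathrm{ss}}$. There is no condition at $p$. Let $\T_0$ be the image of $R^{\ps}_{F,S}$ in $\prod_{\pi\in\Pi}\Zp$.
\end{para}

\begin{thm}\label{dimT}
Let $Z$ be an irreducible component of $\Spec\T_0[\frac1p]$ which contains an absolutely irreducible point. Then $\dim Z\ge2d$.
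\end{thm}

For completely split $p$, bounds of this kind are in \cite{Che11} and \cite[\S3.6]{Pan22}. We follow Chenevier's version of the infinite fern, which compares tangent spaces.

\subsection{The eigenvariety}

\begin{para}\label{Hhat}
Let $D$ be the quaternion algebra over $F$ ramified exactly at the infinite places. Consider the continuous $E$-valued functions on
\[D^\times\backslash\GL_2(\A_F^\infty)/K^p(\A_F^\infty)^\times ,\]
and let $\widehat H$ be the direct summand belonging to $\bar\rho$. Let $\widetilde\T$ be its completed Hecke algebra.

Locally constant functions are dense in $\widehat H$. By the Jacquet-Langlands correspondence, $\widetilde\T$ is therefore reduced, and $\Spec\widetilde\T[\frac1p]$ is the union of $\Spec\T_0[\frac1p]$ and finitely many reducible points. The latter come from functions factoring through the reduced norm.

As a representation of $\PGL_2(O_F\otimes\Z_p)$, the space $\widehat H$ is a direct summand of finitely many copies of the continuous functions on this group. So algebraic vectors are also dense. Hence the points attached to automorphic representations of $D^\times$ of arbitrary weight which are unramified at $p$ are Zariski dense in $\Spec\widetilde\T[\frac1p]$.
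\end{para}

\begin{para}\label{eigen}
Let $\pi$ be such a representation, assumed cuspidal. For each $v\mid p$, choose an eigenvalue of the linearized Frobenius on $D_{\mathrm{cris}}(\rho_\pi|_{G_v})$. There is a crystalline $(\varphi,\Gamma)$-module $\cR(\delta_v)$ of rank one with this eigenvalue, whose Hodge-Tate weight at each embedding is the smaller of the two weights of $\rho_\pi$. Here $\delta_v$ is a character of $F_v^\times$. The eigenline gives a non-zero map
\begin{equation}\label{period}
\cR(\delta_v)\to D_{\mathrm{rig}}(\rho_\pi|_{G_v}).
\end{equation}
We call the pair $(\rho_\pi,(\delta_v)_v)$ \emph{classical}. We call it \emph{distinguished} if the two eigenvalues are distinct for every $v\mid p$. In that case \eqref{period} is unique up to a scalar.

We use the eigenvariety of $\widehat H$ \cite{Buz07,Eme06}. It is a reduced closed subspace
\[\cE\subset(\Spf\widetilde\T)^{\mathrm{rig}}\times\prod_{v\mid p}\Hom(F_v^\times,\mathbb G_m)\]
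with the following standard properties.
\begin{itemize}
\item $\cE$ contains all classical points.
\item $\cE$ is equidimensional of dimension $d$, and locally finite over the weight space $\prod_{v\mid p}\Hom(O_{F_v}^\times,\mathbb G_m)$.
\item Every classical point has a basis of affinoid neighbourhoods in which the distinguished classical points are Zariski dense.
\end{itemize}
The last property comes from the small slope criterion. On a small neighbourhood the slopes are constant. Points of sufficiently regular algebraic weight are then classical and unramified at $p$, and their two Frobenius eigenvalues have different valuations.
\end{para}

The next lemma is a form of \cite[Theorem 3.3.3]{BC09}. It applies at critical points as well.

\begin{lem}\label{lift}
Let $M$ be a $(\varphi,\Gamma)$-module over a reduced affinoid algebra $A$. Suppose that $H^0(M_z)\neq0$ for a Zariski dense set of points $z$, and that $H^0(M_{z_0})$ is one-dimensional. Then the elements of $H^0(M_{z_0})$ lift along every tangent vector at $z_0$.
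\end{lem}

\begin{proof}
By \cite[Theorems 4.4.3, 4.4.5]{KPX14}, the cohomology of $M$ is computed, compatibly with base change, by a complex $C^0\to C^1\to C^2$ of finite projective $A$-modules. On a Zariski neighbourhood of $z_0$ we may assume that the differentials vanish at $z_0$. Then $C^0$ has rank one. The map $C^0\to C^1$ vanishes at a dense set of points, so it is zero.
\end{proof}

\subsection{Proof of Theorem \ref{dimT}}

\begin{para}
Let $Z^\circ\subset Z$ be the non-empty open set of absolutely irreducible points at which $\Spec\widetilde\T[\frac1p]$ is regular. By \ref{Hhat} some classical point lies above $Z^\circ$. The weight map is \'etale on a Zariski dense open subset of $\cE$. So we can find a distinguished classical point $z_1=(z,\delta_1)$, with $z\in Z^\circ$, at which the weight map is \'etale. Let $z_2=(z,\delta_2)$ be obtained by choosing the other eigenvalue at every $v\mid p$.

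After enlarging $E$, these points are rational, and the pseudo-representation is the trace of a representation on a neighbourhood of $z$. The tangent space of $\cE$ at each $z_i$ has dimension at least $d$. It therefore suffices to prove the following. If tangent vectors $\xi_1$ at $z_1$ and $\xi_2$ at $z_2$ have the same image $\xi$ in the tangent space of $Z$, then $\xi_1=\xi_2=0$.
\end{para}

\begin{para}
Let $\rho_\xi$ be the representation over $E[u]/(u^2)$ given by $\xi$. Write the characters given by $\xi_i$ as $\delta_{i,v}(1+u\chi_{i,v})$, with $\chi_{i,v}:F_v^\times\to E$ additive.

By Lemma \ref{lift}, the maps \eqref{period} for $z_1$ and $z_2$ lift to $\rho_\xi$. Their exterior product is a map
\[\cR\big(\delta_{1,v}\delta_{2,v}(1+u(\chi_{1,v}+\chi_{2,v}))\big)\to\cR(\varepsilon^{-1})\otimes E[u]/(u^2).\]
The two eigenlines are distinct, so after inverting $t$ this map is an isomorphism modulo $u$, and hence an isomorphism. Thus the source is crystalline with constant Frobenius. Its Sen weights are then constant as well, and we conclude that
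\begin{equation}\label{sumzero}
\chi_{1,v}+\chi_{2,v}=0 .
\end{equation}

Fix an embedding of $F_v$. At classical points the Sen weight of $\delta_v$ is a root of the Sen polynomial of the Galois representation. By density this holds on a neighbourhood of each $z_i$. At $z$ the Sen polynomial has distinct roots, and $\delta_{1,v}$ and $\delta_{2,v}$ select the same one. A simple root has only one lift, so $\chi_{1,v}$ and $\chi_{2,v}$ agree on $O_{F_v}^\times$. By \eqref{sumzero} both vanish there.

Since the weight map is \'etale at $z_1$, we get $\xi_1=0$. Then $\xi=0$, and $\chi_{2,v}=0$ for all $v$ by \eqref{sumzero}. Hence $\xi_2=0$. \qed
\end{para}

\section{Patching near a modular point}\label{patch}

\subsection{Setup and statement}

\begin{para}\label{image}
Let $F$ be totally real, and let $\rho:G_F\to\GL_2(\cO)$ be continuous and strongly irreducible, with determinant $\varepsilon^{-1}$. Let $F^{\mathrm{tr}}$ be the maximal totally real extension of $F$, and put
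\[\Gamma_0=\rho\big(G_{F^{\mathrm{tr}}(\zeta_{p^\infty})}\big)\subset\SL_2(\cO).\]

The Zariski closure of $\rho(G_F)$ contains $\SL_2$. The normal subgroup $\rho(G_{F^{\mathrm{tr}}})$ contains the non-scalar image of a complex conjugation, so its closure also contains $\SL_2$. Its commutator subgroup lies in $\Gamma_0$. Thus $\Gamma_0$ is Zariski dense in $\SL_2$.

It follows that the Lie algebra of $\Gamma_0$ spans $\mathfrak{sl}_2(E)$. This Lie algebra is semi-simple, because its radical spans a solvable ideal. By Lazard's theorem and Whitehead's lemma, $H^1(\Gamma_0,\mathfrak{sl}_2(E))=0$.

Choose $\gamma_1,\gamma_2,\gamma_3\in\Gamma_0$ which are congruent to $1$ modulo $\varpi$, have distinct eigenvalues, and have linearly independent trace-zero parts. Enlarge $E$ so that it contains these eigenvalues. Let $W=\ad^0\rho$ be the lattice of matrices of trace zero, and put $V=\Hom_\cO(W,E/\cO)(1)$. The three modules
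\begin{equation}\label{three}
V^{\Gamma_0},\qquad H^1(\Gamma_0,V),\qquad\bigcap_j(\gamma_j-1)V
\end{equation}
are finite. For the last one, note that it is dual to $W/\sum_jW^{\gamma_j}$.
\end{para}

\begin{para}[Constants]\label{const}
Choose $a\ge1$ such that $\varpi^a$
\begin{itemize}
\item lies in the product of the annihilators of the modules \eqref{three};
\item is divisible by $2$ and by the difference of the eigenvalues of each $\gamma_j$;
\item kills the quotient of each $V^{\gamma_j}$ by its maximal divisible submodule.
\end{itemize}
Put $c=3a$, and choose $e\ge4$ with $\varpi^{2c+1}\mid p^e$. Finally choose $N=N(\rho)\ge e+2$ so large that
\begin{itemize}
\item the $\cO$-span of $\Gamma_0$ contains $p^{N-1}M_2(\cO)$;
\item a matrix over any $\cO'$ which is congruent to $\gamma_j$ modulo $p^N$ has its eigenvalues in $\cO'$, and they are congruent to those of $\gamma_j$ modulo $p^e$.
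\end{itemize}
By the first condition on $N$, a representation congruent to $\rho$ modulo $p^N$ is absolutely irreducible. These choices depend only on $\Gamma_0$. In particular, \emph{the same $N$ works for the restriction of $\rho$ to any finite totally real extension of $F$}.
\end{para}

\begin{thm}\label{approx}
Let $\rho$ and $N$ be as above. Suppose that $d=[F:\Q]$ is even and that $\rho$ is unramified outside $S=S_p\sqcup\Sigma$. Assume the following.
\begin{itemize}
\item $\rho|_{G_v}$ is trivial modulo $p^N$ for all $v\in S$.
\item There is a cuspidal $\pi'$ of parallel weight two with trivial central character, which is an unramified twist of the Steinberg representation at the places of $\Sigma$ and is unramified at all other finite places. Moreover $\rho_{\pi'}$ has a model $\rho'$ over $\cO$ with $\rho'\equiv\rho\bmod p^N$.
\end{itemize}
Let $w_0\notin S$ be a finite place. Then there is an ideal $\kn$, supported on $\Sigma\cup\{w_0\}$, with the following property. Let $\tilde\rho:G_{F,S}\to\GL_2(\cO')$ be continuous, with determinant $\varepsilon^{-1}$ and $\tilde\rho\equiv\rho\bmod p^N$. Suppose that $\tilde\rho$ is ramified, with unipotent inertia, at each place of $\Sigma$. Then $\tilde\rho$ is pro-modular of tame level $\kn$.
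\end{thm}

We keep these hypotheses for the rest of the section, and put $\bar\rho=\rho\bmod\varpi$.

\subsection{Taylor-Wiles primes}

Taylor-Wiles primes which kill the dual Selmer group up to a bounded exponent are used in \cite{SW99,Pan22,NT23,Tho26}. We need an exponent which is independent of $F$ and $S$. Put $W_\infty=W\otimes E/\cO$, $W_m=W_\infty[\varpi^m]$, $V_m=V[\varpi^m]$ and $V_\infty=V$.

\begin{lem}\label{sigma}
There are $\sigma_1,\dots,\sigma_r\in G_{F,S}$ with $\rho(\sigma_i)\in\{\gamma_1,\gamma_2,\gamma_3\}$ such that $\varpi^a$ kills the kernel of
\[H^1(G_{F,S},V)\to\bigoplus_iV/(\sigma_i-1)V .\]
\end{lem}

\begin{proof}
The source is an Artinian $\cO$-module. So it is enough to show that $\varpi^a$ kills the class of a cocycle $\phi$ which satisfies $\phi(\sigma)\in(\sigma-1)V$ whenever $\rho(\sigma)$ is one of the $\gamma_j$.

The group $\ker\rho$ acts trivially on $V$. Comparing $\sigma$ and $\tau\sigma$ for $\tau\in\ker\rho$, we find $\phi(\tau)\in\bigcap_j(\gamma_j-1)V$. So after multiplication by the annihilator of this module, $\phi$ is inflated from $\rho(G_F)$. By inflation-restriction for the normal subgroup $\Gamma_0$, the group $H^1(\rho(G_F),V)$ is killed by the product of the other two annihilators.
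\end{proof}

\begin{para}
Note that $\varepsilon(\sigma_i)=1$. By Chebotarev's theorem we can choose sets $Q_n=\{q_{1,n},\dots,q_{r,n}\}$ of $r$ places outside $S$, together with decomposition groups, such that
\[N(q_{i,n})\equiv1\bmod p^n,\qquad\Frob_{q_{i,n}}\to\sigma_i\ \text{ in }G_{F,S}.\]
From now on $n$ is large. For $m\le\infty$ put
\[\mathcal Z_m=\big\{(\phi,(b_v)_{v\in S})\in Z^1(G_{F,S\cup Q_n},W_m)\times W_m^{S}\ :\ \phi|_{G_v}=\partial b_v\big\}.\]
Then $\mathcal Z_m=\mathcal Z_\infty[\varpi^m]$. Put $g=3+r-d$.
\end{para}

\begin{lem}\label{selmer}
We have $g\ge0$, and $\varpi^{2a}\mathcal Z_\infty$ embeds in $(E/\cO)^g$.
\end{lem}

\begin{proof}
Let $\mathcal C$ be the list consisting of the $\sigma_i$ and one complex conjugation $c_v$ for each real place. Put
\[\mathcal H_m=\ker\Big(H^1(G_{F,S},V_m)\to\bigoplus_{\sigma\in\mathcal C}V_m/(\sigma-1)V_m\Big).\]
We first show that $\ell(\mathcal H_{2a+1})\le\ell(\mathcal H_{2a})$.

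Let $\widetilde{\mathcal H}_m$ be the module of pairs $(\phi,(b_\sigma)_{\sigma\in\mathcal C})$, where $\phi$ is a cocycle with values in $V_m$, $b_\sigma\in V_m$ and $\phi(\sigma)=(\sigma-1)b_\sigma$. Then $\widetilde{\mathcal H}_m=\widetilde{\mathcal H}_\infty[\varpi^m]$, and
\begin{equation}\label{count}
\ell(\widetilde{\mathcal H}_m)=\ell(\mathcal H_m)+3m-\ell(V_m^{G_F})+\sum_{\sigma\in\mathcal C}\ell(V_m^\sigma).
\end{equation}
The natural map $V\oplus\bigoplus_\sigma V^\sigma\to\widetilde{\mathcal H}_\infty$ has cokernel $\mathcal H_\infty$, which is killed by $\varpi^a$. Each $\varpi^aV^\sigma$ is divisible; for $\sigma=c_v$ this holds because $2\mid\varpi^a$. So $\varpi^{2a}\widetilde{\mathcal H}_\infty$ lies in a divisible module of corank at most $3+\sum_\sigma\operatorname{corank}V^\sigma$. This number bounds the increase of the left side of \eqref{count} from $m=2a$ to $m=2a+1$. It is also exactly the increase of the terms on the right other than $\ell(\mathcal H_m)$. This proves the claim.

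Now let $m\in\{2a,2a+1\}$. Consider the Selmer group of $W_m$ with the zero condition at $S$ and no condition at $Q_n$ or at infinity. For large $n$ its dual Selmer group is $\mathcal H_m$. Apply the Greenberg-Wiles formula \cite[8.7.9]{NSW08}, and the local Euler characteristic formula at $Q_n$. The terms $\ell(W_m^{G_F})$ and $\ell(W_m^{G_v})$, $v\in S$, cancel when we pass from classes to elements of $\mathcal Z_m$. We obtain
\[\ell(\mathcal Z_m)=\ell(\mathcal H_m)-\ell(V_m^{G_F})+3m+\sum_i\ell(V_m^{\sigma_i})+\sum_{v\mid\infty}\big(\ell(W_m^{c_v=-1})-3m\big).\]
From $m=2a$ to $m=2a+1$, each term of the first sum increases by $1$. Each term of the second sum decreases by $1$, because $\rho$ is odd. Hence
\[\dim_\F(\varpi^{2a}\mathcal Z_\infty)[\varpi]=\ell(\mathcal Z_{2a+1})-\ell(\mathcal Z_{2a})\le g .\qedhere\]
\end{proof}

\begin{para}[Deformation rings]\label{Rn}
Let $R_n\in C_\cO$ represent the functor sending $A$ to the set of tuples $(\varrho,(\alpha_v)_{v\in S},(\psi_q)_{q\in Q_n})$, where
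\begin{itemize}
\item $\varrho:G_{F,S\cup Q_n}\to\GL_2(A)$ lifts $\bar\rho$ and has determinant $\varepsilon^{-1}$;
\item $\alpha_v\in\ker(\SL_2(A)\to\SL_2(\F))$;
\item $\psi_q:G_q\to1+\km_A$ is a character with $\tr\varrho|_{G_q}=\psi_q+\varepsilon^{-1}\psi_q^{-1}$.
\end{itemize}
Let $R_{\loc}$ be the completed tensor product over $v\in S$ of the lifting rings of $\bar\rho|_{G_v}$ with determinant $\varepsilon^{-1}$. The lifts $\alpha_v^{-1}\varrho\alpha_v$ give a map $R_{\loc}\to R_n$.

Fix a choice $\mathbf e$ of one eigenvalue of each $\rho(\sigma_i)$. The representations $\rho,\rho',\tilde\rho$ then give points $x_n,x'_n,y_n$ of $R_n$. For these we take $\alpha_v=1$, and we take $\psi_q$ unramified, sending $\Frob_q$ to the eigenvalue near the chosen one. By \ref{const} the three points are congruent modulo $p^e$.

Let $I_n=\ker x_n$, and let $C_n$ be the quotient of $I_n/I_n^2$ by the image of the kernel of $x_n$ on $R_{\loc}$. The Pontryagin dual of $C_n$ maps to $\mathcal Z_\infty$ by forgetting the $\psi_q$. An element of the kernel deforms only the $\psi_q$. The trace relation on the Frobenius coset of $G_q$ shows that such an element is killed by $\varpi^a$. By Lemma \ref{selmer}, $\varpi^cC_n$ is generated by $g$ elements. We may therefore choose maps of $R_{\loc}$-algebras
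\[P:=R_{\loc}[[X_1,\dots,X_g]]\to R_n,\]
sending the $X_j$ into $I_n$, which satisfy \eqref{cot}.
\end{para}

\subsection{The patched Hecke algebra}

\begin{para}
For $q\in Q_n$ let $\Delta_q$ be the quotient of $O_{F_q}^\times$ of order $p^n$, and put $\Delta_n=\prod_q\Delta_q$. The ratio of the diagonal entries maps the Iwahori subgroup at $q$ onto $\Delta_q$. Let $K_q$ be the kernel. For $0\neq s\in O_{F_q}$ put $U(s)=[K_q\smat{s}{0}{0}{1}K_q]$.

Let $\Pi_n$ be the set of pairs $(\pi,(\psi_q))$ of the following kind. The representation $\pi$ is as in \ref{T0}, except that its level at $q\in Q_n$ is $K_q$. Each $\psi_q:F_q^\times\to\Zp^\times$ is a residually trivial character, and $\pi_q^{K_q}$ contains an eigenvector for all $U(s)$ with eigenvalues $\psi_q(s)$. By local-global compatibility,
\[\tr\rho_\pi|_{G_q}=\psi_q+\varepsilon^{-1}\psi_q^{-1}.\]
Let $\T_n\subset\prod_{\Pi_n}\Zp$ be the closed $\cO$-algebra generated by the traces $t(\sigma)=(\tr\rho_\pi(\sigma))_\pi$ and the values of the $\psi_q$. It is an algebra over $\cO[\Delta_n]$.

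Let $\T_n^\square$ be the quotient of $R_n\widehat\otimes\T_n$ in which the two traces, and the two characters $\psi_q$, are identified. The map $R_n\to\T_n^\square$ is surjective.
\end{para}

\begin{para}
All these rings have a bounded number of generators. Indeed, let $L$ be the splitting field of $\bar\rho$. All the representations involved factor through the Galois group over $F$ of the maximal pro-$p$ extension of $L$ unramified outside $S\cup Q_n$. By class field theory this group has a bounded number of topological generators $g_1,\dots,g_h$. By the trace identities for $2\times2$ matrices, the trace of any word in them is a polynomial over $\cO$ in the traces of the products $g_{i_1}\cdots g_{i_k}$ with $i_1<\dots<i_k$.

So \ref{limit} gives maps
\[P\to R_\infty\twoheadrightarrow\T_\infty^\square\leftarrow\T_\infty\]
and points $x,x',y$ of $R_\infty$. Condition \eqref{cot} passes to the limit, and $x'$ and $y$ are close. The point $x'$ factors through $\T_\infty^\square$. Choose generators $1+a_i$ of the groups $\Delta_{q_{i,n}}$. Then $\T_\infty$ is an algebra over $\cO[[a_1,\dots,a_r]]$. Put $\kb=(a_1,\dots,a_r)$.

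A sequence $\sigma\in\mathbf G:=\prod_nG_{F,S\cup Q_n}$ has a trace $t(\sigma)\in\T_\infty$. It also has a limit $\sigma_\infty\in G_{F,S}$.
\end{para}

\begin{para}
Let $\Xi$ be the set of pairs $z=(\pi,(\lambda_i))$, where $\pi\in\Pi$, each $\rho_\pi(\sigma_i)$ has distinct eigenvalues, and $\lambda_i$ is one of them. Choose for $\psi_{q_{i,n}}$ the unramified character given by the eigenvalue of Frobenius near $\lambda_i$. This gives points $z_n$ of $\T_n$ with values in a fixed $\cO'$. We denote their limit by $z:\T_\infty\to\cO'$.
\end{para}

The Hecke operator $h_n$ below plays the role of the element which kills the new forms in \cite[\S4.4]{Pan22}.

\begin{lem}\label{trace}
Let $z\in\Xi$ and $j\ge1$. For $\cO'$ large enough there are $0\ne\kappa\in\cO'$ and an $\cO[[a_1,\dots,a_r]]$-linear map
\[\tau:\T_\infty\to\cO'[[a_1,\dots,a_r]]/\kb^j\]
such that $\tau(f)\equiv\kappa\,z(f)\bmod\kb$ for all $f$.
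\end{lem}

\begin{proof}
Choose a level $K_p$ at $p$ such that $\pi$ has $K_p$-fixed vectors, and so small that $D^\times/F^\times$ acts freely on $\GL_2(\A_F^\infty)/K_pK^p(\A_F^\infty)^\times$. Consider the $\cO'$-valued automorphic forms on $D^\times$ of weight two and trivial central character, whose level is $K_q$ at $q\in Q_n$ and is given by $K_pK^p$ elsewhere. Let $M_n$ be the localization of this space at the maximal ideal determined by $z_n$. It is finite free over $\cO'[\Delta_n]$, and $M_n/\kb M_n$ is the corresponding space with Iwahori level at $Q_n$.

Put $U_q=U(\varpi_q)$. Let $h_n$ be the product of the following Hecke operators.
\begin{itemize}
\item $T_w^2-(1+N(w))^2$ for one fixed $w\notin S$. It kills the forms which factor through the reduced norm.
\item For each of the finitely many cuspidal $\pi''\ne\pi$ occurring at level $K_pK^p$, one fixed operator $T_w-T_w(\pi'')$ which is non-zero on $\pi$.
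\item $U_q^2-1$ for $q\in Q_n$. At Iwahori level it kills the forms which are Steinberg at $q$.
\item $U_q-N(q)z_n(U_q)^{-1}$ for $q\in Q_n$.
\end{itemize}
On $(M_n/\kb M_n)[\frac1p]$, the operator $h_n$ is $z_n(h_n)$ times the projector onto the $z_n$-eigenspace. The dimension $\mu>0$ of this eigenspace is independent of $n$. The two eigenvalues of $\rho_\pi(\sigma_i)$ are distinct and have product $1$, so $\lambda_i^2\neq1$. Hence $z_n(h_n)$ tends to a non-zero limit.

For a Hecke operator $f$ put
\[\tau_n(f)=\operatorname{Tr}_{\cO'[\Delta_n]}(h_n^jf\mid M_n).\]
Applying the characters of $\Delta_n$, we see that $\tau_n(f)$ depends only on the eigenvalues of $f$ on finitely many elements of $\Pi_n$. So $\tau_n$ defines an $\cO[\Delta_n]$-linear map $\T_n\to\cO'[\Delta_n]$, and
\[\tau_n(f)\equiv\mu\,z_n(h_n)^jz_n(f)\bmod\kb .\]

If $z_n(f)=0$, then $h_nfM_n\subseteq\kb M_n$. Thus $\tau_n(\kq_n^j)\subseteq\kb^j$, where $\kq_n=\ker z_n$. The ring $\T_n/(\kq_n,\varpi)$ has length at most the rank of $\cO'$ over $\cO$. It follows that for each $m$, the map $\tau_n\bmod(\kb^j,\varpi^m)$ kills a power of the maximal ideal of $\T_n$ which is independent of $n$. Hence the $\tau_n$ have a limit $\tau$ on $\T_\infty$, and it has the required properties.
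\end{proof}

\begin{prop}\label{dimTinf}
$\dim(\T_\infty)_{x'}\ge2d+r$.
\end{prop}

\begin{proof}
Let $\T_Z$ be the quotient of $\T_0$ by a minimal prime whose component contains $\rho'$. Put
\[\mathcal A=\T_Z[U_1,\dots,U_r]/(U_i^2-t(\sigma_i)U_i+1).\]
The discriminants are non-zero at $\rho'$. The elements of $\Pi$ lying on $\Spec\T_Z$ are dense in it. Hence $\mathcal A$ embeds in the product of the fields given by the points of $\Xi$ above $\Spec\T_Z$. The map from $\T_\infty$ to this product sends $t(\sigma)$ to $t(\sigma_\infty)$, sends the limit of $U_{q_{i,n}}$ to $U_i$, and sends $a_i$ to $0$. So it is a surjection $\T_\infty\to\mathcal A$.

Let $\kp$ be the inverse image of a minimal prime of $\mathcal A$ contained in $\ker x'$. As $\mathcal A$ is finite free over the complete local domain $\T_Z$, Theorem \ref{dimT} gives $\dim(\T_\infty/\kp)_{x'}\ge2d$. It remains to show that $\kp$ has height at least $r$.

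Suppose that $\sum_{|\nu|=k}f_\nu a^\nu=0$ in $\T_\infty$. Apply Lemma \ref{trace} with $j=k+1$. We get $z(f_\nu)=0$ for all $\nu$ and all $z\in\Xi$, and so $f_\nu\in\kp$. After clearing denominators, this says that $a_1,\dots,a_r$ are analytically independent in $(\T_\infty)_\kp$. Thus the ideal they generate has analytic spread $r$. The analytic spread is at most the dimension of the local ring \cite[Chapter 8]{HS06}.
\end{proof}

\begin{prop}\label{dimframe}
$\dim(\T_\infty^\square)_{x'}\ge2d+r+3+3|S|$.
\end{prop}

\begin{proof}
Let $\mathcal T$ be the completion of $(\T_\infty)_{x'}$. The function $t:\mathbf G\to\mathcal T$ is a pseudo-character. It lifts the trace of the absolutely irreducible representation $\sigma\mapsto\rho'(\sigma_\infty)$. By \cite{Rou96}, it is the trace of a lift $\varrho_0:\mathbf G\to\GL_2(\mathcal T)$ of this representation.

Let $B$ be the power series ring over $\mathcal T$ in $3+3|S|$ variables, regarded as coordinates of points $\beta$ and $(\alpha_v)_{v\in S}$ of the formal group of $\SL_2$. Put $\varrho=\beta\varrho_0\beta^{-1}$. We claim that $\varrho$, the $\alpha_v$ and the map $\T_\infty\to B$ come from a homomorphism $\T_\infty^\square\to B$.

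Choose $g_1,\dots,g_4\in\mathbf G$ whose images form a basis of $M_2(B)$, and let $e_1,\dots,e_4$ be the dual basis for the trace form. Then
\begin{equation}\label{entries}
\varrho(\sigma)=\sum_kt(\sigma g_k)e_k .
\end{equation}
Pass to an Artinian quotient of $B$. In it, let $B^0$ be the $\cO$-algebra generated by the image of $\T_\infty$ and the entries of the $\alpha_v$ and of all $\varrho(\sigma)$. These elements have residues in $\cO$, and by \eqref{entries} they span a finitely generated $\cO$-module. So $B^0$ is finite over $\cO$ and lies in $C_\cO$.

Fix $m$. By \eqref{entries}, the matrix $\varrho(\sigma)\bmod\varpi^mB^0$ depends only on the $t(\sigma g_k)$ modulo a fixed power of the maximal ideal of $\T_\infty$. Hence $\varrho\bmod\varpi^m$ is a limit of locally constant maps
\[\varrho_n:G_{F,S\cup Q_n}\to M_2(B^0/\varpi^m).\]
For almost all $n$, the map $\varrho_n$ is a homomorphism which lifts $\bar\rho$, has determinant $\varepsilon^{-1}$, and has the trace given by $\T_n\to B^0/\varpi^m$. For otherwise we could choose counterexamples for almost all $n$, and they would form a counterexample in $\mathbf G$. So we get maps $\T_n^\square\to B^0/\varpi^m$. Their limits are compatible as $m$ and the Artinian quotient vary. This proves the claim.

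The induced map from the completion of $(\T_\infty^\square)_{x'}$ to $B$ is surjective, as we check on cotangent spaces. Its image contains $\mathcal T$ and the coordinates of the $\alpha_v$. The entries of $\varrho$ supply the coordinates of $\beta$, because $\rho'$ has no non-zero invariants in $\mathfrak{sl}_2(E)$. Now apply Proposition \ref{dimTinf}.
\end{proof}

\begin{prop}\label{support}
For every choice $\mathbf e$ of eigenvalues, $y$ factors through $\T_\infty^\square$.
\end{prop}

\begin{proof}
For $v\in S$ the representation $\pi'_v$ is generic, so $\Hom_{G_v}(\rho',\rho'(1))=0$. By local duality, $H^2(G_v,\ad^0\rho'\otimes E)=0$. Hence $P_{x'}$ is regular, of dimension
\[3d+3|S|+g=2d+r+3+3|S| .\]
With Proposition \ref{dimframe}, this gives condition (1) of Lemma \ref{ball} for the kernel $J$ of $R_\infty\to\T_\infty^\square$.

For condition (2), apply Proposition \ref{family} to $r_v^0=\rho'|_{G_v}$ and $r_v^1=\tilde\rho|_{G_v}$. We get a map $R_{\loc}\to\cD$. Extend it to $P$ by $X_j\mapsto(1-X)x'(X_j)+Xy(X_j)$. The result is congruent to $x$ modulo $p^e$, so it is close. It specializes to $x'$ and to $y$.
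\end{proof}

\subsection{Removing the Taylor-Wiles primes}

The argument below combines the duality between Hecke algebras and $q$-expansions with the usual way of lowering the level of a form whose expansion is supported on the multiples of a prime. The use of both roots of the Hecke polynomial is similar to the doubling in \cite{CG18}.

\begin{para}
Let $\cS$ be the space over $\Qp$ of holomorphic Hilbert cusp forms of parallel weight two with trivial central character which are fixed by $K_0(p^s)$ for some $s$. The level away from $p$ is arbitrary. Let $\mathbf a(u,f)$, $u\in(\A_F^\infty)^\times$, be the Fourier coefficients of $f$. We normalize them so that for a newform they are the coefficients of its $L$-series. At a finite place $w\nmid p$ we then have
\begin{equation}\label{mirabolic}
\mathbf a\big(u,\smat{s}{b}{0}{1}f\big)=|s|_w\,e_w(bu_w)\,\mathbf a(us,f),
\end{equation}
where $e_w$ is an additive character of $F_w$ with conductor $O_{F_w}$. Let $\cS^+\subset\cS$ consist of the forms with all coefficients in $\Zp$.

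Let $K$ be a sufficiently small level which is maximal at $p$. Consider the cuspidal forms of parallel weight two on the ordinary locus of the Hilbert modular variety of level $K$ over $\Zp/\varpi^m$. Let $\cV_m$ be the direct limit of these spaces over $K$. We use three standard facts; see \cite{Kat78}, \cite[Chapter 4]{Hid04} and, for the integral models and their compactifications at ramified primes, \cite{DP94,RX17,Dia22}.
\begin{enumerate}
\item[(V1)] $\GL_2(\A_F^{\infty,p})$ acts smoothly on $\cV_m$, and the $K$-invariants are the forms of level $K$. Formula \eqref{mirabolic} holds in $\cV_m$. An element of $\cV_m$ is determined by its Fourier coefficients.
\item[(V2)] $\cS^+$ is stable under $\GL_2(\A_F^{\infty,p})$. There is an equivariant map $\cS^+\to\cV_m$ which reduces Fourier coefficients modulo $\varpi^m$.
\item[(V3)] Let $f\in\cV_m^K$. The product of $f$ with a suitable power of the Hasse invariant, lifted modulo $\varpi^m$, is the reduction of a classical cusp form of level $K$ and some parallel weight $k\ge2$. Multiplication by this power is injective and commutes with the Hecke operators away from $p$.
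\end{enumerate}
Fact (V1) is \'etale descent together with the $q$-expansion principle. The latter holds because each geometric connected component has an irreducible special fibre. For (V2), one restricts a form to the ordinary locus by means of the canonical subgroup and applies the same principle. Fact (V3) follows from the ampleness of the Hodge bundle on the minimal compactification, where the sheaf of cusp forms commutes with base change.
\end{para}

\begin{proof}[Proof of Theorem \ref{approx}]
Let $K$ be $K_0(w^3)$ at each $w\in\Sigma$, a sufficiently small principal congruence subgroup at $w_0$, and maximal elsewhere. Choose $\kn$, supported on $\Sigma\cup\{w_0\}$, divisible by the conductor of every cuspidal representation with $K$-fixed vectors. Put
\[A=\cO'[U_1,\dots,U_r]/(U_i^2-\tr\tilde\rho(\sigma_i)U_i+1).\]
This ring embeds in $\prod_{\mathbf e}\cO'$. Proposition \ref{support}, applied to all $\mathbf e$, gives a map $\T_\infty\to\prod_{\mathbf e}\cO'$. It sends the generators of $\T_\infty$ into $A$, so it takes values in $A$.

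Fix $m$. For almost all $n$ we obtain a continuous homomorphism $\lambda:\T_n\to A/\varpi^m$ such that, writing $q_i=q_{i,n}$,
\[\lambda(t(\sigma))=\tr\tilde\rho(\sigma),\qquad\lambda(\psi_{q_i}(s))=U_i^{\operatorname{ord}(s)}\]
for all $\sigma$ and $s$. Fix such an $n$, large enough that $w_0\notin Q_n$ and that $\tilde\rho(\Frob_{q_i})\equiv\tilde\rho(\sigma_i)\bmod\varpi^m$.

\emph{Step 1: a form with prescribed coefficients.} For $u\in(\A_F^\infty)^\times$ define $T(u)\in\T_n$ as a product of local factors. The factor at $w$ is zero if $u_w$ is not integral. Otherwise it is
\begin{itemize}
\item the value at $u_w$ of the characteristic function of $O_{F_w}^\times$, if $w\in S$;
\item $\psi_w(u_w)$, if $w\in Q_n$;
\item the coefficient of $X^{\operatorname{ord}(u_w)}$ in $(1-t(\Frob_w)X+N(w)X^2)^{-1}$, for other $w$.
\end{itemize}
By the theory of the Kirillov model, each element of $\Pi_n$ gives a form in $\cS$ whose coefficients are its values on the $T(u)$. This form is fixed by $K_q$ at $q\in Q_n$, and by $K$ away from $p$ and $Q_n$.

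Let $L:A\to\cO'$ be the coefficient of $U_1\cdots U_r$ in the basis of square-free monomials. By compactness, $L\circ\lambda$ factors through the image of $\T_n$ in a finite subproduct of $\prod_{\Pi_n}\Zp$. That image is reduced and finite free over $\cO$, so $L\circ\lambda$ lifts to an $\cO'$-valued linear form on it. The set $\Pi_n$ is stable under $\Gal(\Qp/E)$. Hence the lift is a $\Qp$-linear combination of elements of $\Pi_n$. The same combination of the corresponding forms is an element $f\in\cS^+$ with
\[\mathbf a(u,f)\equiv L(\lambda(T(u)))\bmod\varpi^m .\]

\emph{Step 2: lowering its level.} Let $f'\in\cV_m$ be the image of
\[\prod_{q\in Q_n}N(q)\smat{\varpi_q}{0}{0}{1}\cdot f .\]
By \eqref{mirabolic}, $\mathbf a(u,f')$ is the reduction of $\mathbf a(u\prod_q\varpi_q,f)$.

Consider the ring $\cO'[U]/(U^2-bU+1)$ with basis $1,U$. The coefficient of $U$ in $U^{k+1}$ is zero for $k=-1$. For $k\ge0$ it is the coefficient of $X^k$ in $(1-bX+X^2)^{-1}$. Hence $\mathbf a(u,f')$ vanishes unless $u$ is integral. For integral $u$ it is the coefficient at the ideal of $u$ in the formal Dirichlet series
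\[\prod_{w\notin S}\det\big(1-\tilde\rho(\Frob_w)N(w)^{-s}\big)^{-1}\pmod{\varpi^m}.\]

Let $q\in Q_n$. By (V1) and \eqref{mirabolic}, $f'$ is fixed by $\smat{s}{b}{0}{1}$ for $s\in O_{F_q}^\times$ and $b\in O_{F_q}$. Since $f$ is fixed by $K_q$, the form $f'$ is also fixed by $\smat{1}{0}{b}{1}$ for $b\in O_{F_q}$. These matrices generate $\GL_2(O_{F_q})$. Therefore $f'\in\cV_m^K$.

\emph{Step 3: conclusion.} The form $f'$ has trivial central character, and $\mathbf a(1,f')=1$. By (V1) it is an eigenvector of $T_w$ with eigenvalue $\tr\tilde\rho(\Frob_w)$ for all $w\notin S\cup\{w_0\}$. By (V3), this system of eigenvalues modulo $\varpi^m$ factors through the Hecke algebra of the classical cusp forms of some weight $k$ and level $K$. So the map
\[R^{\ps}_{F,S\cup\{w_0\}}\to\cO'/\varpi^m\]
attached to $\tilde\rho$ factors through $\T(\kn)$. As $m$ was arbitrary, $\tilde\rho$ is pro-modular of tame level $\kn$.
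\end{proof}

\section{Approximation by abelian varieties}\label{av}

We use Taylor's method \cite{Tay02} with a level structure modulo $p^N$; compare \cite[\S3]{Tho26}. We allow arbitrary extensions of the local fields, but we must control the reduction type at every finite place.

\subsection{Integral points}

\begin{para}\label{MB}
Recall the theorem of Moret-Bailly \cite{MB89}, in the form of \cite[Proposition 3.1.1]{BLGGT14}. Let $Y$ be a smooth geometrically connected variety over a number field $F$, and let $T$ be a finite set of places. For $v\in T$, let $L_v/F_v$ be a finite Galois extension and $\Omega_v\subset Y(L_v)$ a non-empty open Galois-stable subset. Then $Y$ has a point over a finite extension $F_1/F$ such that, at every place above $v\in T$, the completion of $F_1$ is $L_v$ and the point lies in $\Omega_v$.
\end{para}

\begin{lem}\label{integral}
Suppose in addition that $\dim Y\ge2$ and that $Y$ is open in a projective variety, with finite non-empty complement $B$. Fix a model of $Y$ over a ring $O_F[\frac1n]$. Let $T$ consist of the infinite places and all places above a sufficiently large finite set of rational primes. Then the point in \ref{MB} can be chosen integral outside $T$.
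\end{lem}

\begin{proof}
Choose a projective embedding in which the coordinate $X_0$ has no zero on $B$. Take $T$ so large that two conditions hold over the $T$-integers: $X_0$ has no zero on the closure of $B$, and the model is the complement of that closure in the closure of $Y$.

Let $P_0$ be a point given by \ref{MB}. Let $\mathcal L$ be the space of forms of degree $k$ vanishing on $B$. For large $k$, this space defines an immersion of $Y$, and some $f_0\in\mathcal L$ vanishes at $P_0$ with non-zero differential on $Y$. For $f\in\mathcal L$ let $H_f\subset Y$ be the zero locus of $X_0^k+f$. If $f$ has $T$-integral coefficients, then every algebraic point of $H_f$ is integral outside $T$. By Bertini's theorem, $H_f$ is smooth and geometrically connected for $f$ in a dense Zariski open subset $\mathcal U\subset\mathcal L$.

By the implicit function theorem, any form which is $v$-adically near $f_0$ has a zero in $\Omega_v$. Choose $f_1\in\mathcal U$ near $f_0$ at all $v\in T$. There are infinitely many rational numbers $\mu$ which are large at all $v\in T$ and make $\mu f_1$ integral outside $T$. For all but finitely many of them $\mu f_1\in\mathcal U$. The variety $H_{\mu f_1}$ is the zero locus of $f_1+\mu^{-1}X_0^k$, so it meets every $\Omega_v$. Now apply \ref{MB} to $H_{\mu f_1}$.
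\end{proof}

\subsection{Hilbert-Blumenthal abelian varieties}

\begin{prop}\label{hbav}
Let $F$ be totally real and let $\rho:G_F\to\GL_2(\cO)$ be continuous with determinant $\varepsilon^{-1}$. Let $N\ge1$, and let $\Sigma$ be a finite set of finite places prime to $p$. There exist a finite totally real extension $F_1/F$, a totally real field $M$ with a prime $\kp$ such that $M_\kp\cong E$, and an abelian variety $A/F_1$ of dimension $[M:\Q]$ with real multiplication by $O_M$, with the following properties.
\begin{enumerate}
\item In a suitable basis, the dual of $T_\kp A$ is congruent to $\rho|_{G_{F_1}}$ modulo $p^N$.
\item $A$ has potentially totally toric reduction above $\Sigma$, and potentially good reduction at all other finite places.
\end{enumerate}
\end{prop}

\begin{proof}
By Krasner's lemma and weak approximation there is such a field $M\neq\Q$. Consider polarized abelian varieties with real multiplication by $O_M$ as in \cite{Rap78}. We take the polarization module to be that of $C\otimes O_M$, where $C$ is an elliptic curve. For large $k$, let $Y/F$ be the fine moduli space of such varieties with an isomorphism $A[\kp^k]\cong\rho^\vee/\varpi^k$ carrying the Weil pairing to the determinant.

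The variety $Y$ is a twist of a geometrically connected Hilbert modular variety. It is smooth of dimension $[M:\Q]\ge2$, and its minimal compactification has finite boundary. The universal abelian variety extends over a model of $Y$. Let $T$ be as in Lemma \ref{integral}, and containing $\Sigma$.

At a finite place, the abelian varieties in question have either potentially good or potentially totally toric reduction. Each condition defines an open set of local points, since potentially good reduction means integrality in a coarse moduli scheme. Both sets are non-empty over a large enough local field, as the examples $C\otimes O_M$ show. This defines $\Omega_v$ for the finite places $v\in T$.

It remains to see that $Y(F_v)$ is non-empty for each real place $v$. In a basis compatible with the pairing, complex conjugation acts on $\rho^\vee$ by a matrix $\smat{1}{b}{0}{-1}$. Choose $\tilde b\in O_M$ congruent to $b$ modulo $\kp^k$, and let $\tilde c=\smat{1}{\tilde b}{0}{-1}$ act on $O_M^2$. At each real embedding of $M$, choose a complex structure on $\mathbb R^2$ which anticommutes with $\tilde c$. Choose its sign so that the determinant is a Riemann form. Then $(O_M^2\otimes\mathbb R)/O_M^2$ is a polarized abelian variety, and $\tilde c$ descends it to $\mathbb R$. It has the required level structure.

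We conclude by Lemma \ref{integral}, with $L_v=\mathbb R$ at the infinite places.
\end{proof}

\section{The main theorem}\label{final}

\subsection{A neighbourhood of a strongly irreducible point}

\begin{prop}\label{nbhd}
Let $\rho_1,\dots,\rho_s:G_F\to\GL_2(\cO)$ be continuous, strongly irreducible, totally odd and finitely ramified. After enlarging $E$, there are a finite totally real Galois extension $F'/F$ and an integer $N'$ with the following properties. We may require $F'$ to contain any given finite totally real extension of $F$.
\begin{enumerate}
\item Each $\rho_i|_{G_{F'}}$ has unipotent inertia at all places prime to $p$. Let $\Sigma_i$ be the set of those places where it ramifies.
\item For each $i$ and each finite place $w_0\notin S_p\cup\Sigma_i$ of $F'$, there is a tame level $\kn_i$ supported on $\Sigma_i\cup\{w_0\}$ for which the following holds. Let
\[\varrho:G_{F',S_p\cup\Sigma_i}\to\GL_2(\cO')\]
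be continuous and congruent to $\rho_i$ modulo $p^{N'}$. Suppose that it is ramified, with unipotent inertia, at all places of $\Sigma_i$. Then $\varrho$ is pro-modular of tame level $\kn_i$.
\end{enumerate}
\end{prop}

\begin{proof}
We repeatedly replace $F$ by a finite totally real extension. By Krasner's lemma, the completions of such an extension can be made to contain given local extensions at finitely many places. Grothendieck's monodromy theorem therefore lets us assume (1).

The characters $\varepsilon\det\rho_i$ are totally even, so we may assume that they are trivial modulo $p^3$. They then have square roots with values in $1+p^2\cO$. By Lemma \ref{twist} we may twist and assume that $\det\rho_i=\varepsilon^{-1}$.

Enlarge $E$ as in \ref{image}, and choose $N$ as in \ref{const} for all $i$ at once. Proposition \ref{hbav} gives, over a common totally real field, abelian varieties $A_i$ which approximate $\rho_i$ modulo $p^N$ and are potentially toric exactly at $\Sigma_i$. After a further extension we may assume that this field is Galois over the original one and has even degree, that the $A_i$ are semi-stable, and that $\rho_i|_{G_v}$ is trivial modulo $p^N$ for $v\in S_p\cup\Sigma_i$.

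The $\kp$-adic Tate module of $A_i$ is absolutely irreducible by \ref{const}. By Faltings' theorem, so are the other members of its compatible system. This system has rank two and is regular and totally odd. Finitely many such systems become automorphic over a common finite totally real extension $F'$, which can be taken Galois over the original field \cite[Theorem 5.4.1]{BLGGT14}.

The constant $N$ has not changed under these base changes. So Theorem \ref{approx} applies to each $\rho_i$ over $F'$. Put $N'=N+1$, and let $\varrho$ be as in (2). The character $(\varepsilon\det\varrho)^{-1/2}$ is trivial modulo $p^N$ and unramified outside $p$. The twist of $\varrho$ by it satisfies the hypotheses on $\tilde\rho$ in Theorem \ref{approx}. We conclude by Lemma \ref{twist}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{para}
Choose $E$ so that $\bar\rho$ takes values in $\GL_2(\F)$. Let $R^\square$ be its universal lifting ring for the group $G_{F,S}$, with no condition on the determinant. After enlarging $E$, the irreducible components of $\Spec R^\square[\frac1p]$ are geometrically irreducible. Let $Y_1,\dots,Y_s$ be those which contain an absolutely irreducible totally odd point. All points of $Y_i$ are then totally odd.

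Every $\rho$ as in Theorem \ref{main} has, over a large enough $\cO'$, a lattice with semi-simple reduction. So it defines a point of some $Y_i$.
\end{para}

\begin{lem}
The strongly irreducible points form a non-empty Zariski open subset of $Y_i$.
\end{lem}

\begin{proof}
Suppose that a point is absolutely irreducible but not strongly irreducible. Then it is induced from a quadratic extension, or its projective image is $A_4$, $S_4$ or $A_5$. Only finitely many extensions of degree at most $60$ are unramified outside $S$. So all such points become abelian over one fixed number field, and openness follows.

Let $\varrho$ be an absolutely irreducible point of $Y_i$ which lies on no other component. By obstruction theory and the global Euler characteristic formula, the locus with determinant $\det\varrho$ has dimension at least
\[\dim Z^1(G_{F,S},\ad^0\varrho)-\dim H^2(G_{F,S},\ad^0\varrho)=3+2[F:\Q]\]
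at $\varrho$. By class field theory, the induced representations with this determinant form a locus of dimension at most $3+[F:\Q]$. Those with projective image $A_4$, $S_4$ or $A_5$ form finitely many conjugacy classes. Hence the open subset is non-empty.
\end{proof}

\begin{para}
Apply Grothendieck's monodromy theorem to the generic points of the $Y_i$. We get a finite totally real extension $F_1/F$ over which inertia acts unipotently, at all places prime to $p$, at every point of every $Y_i$. Let $\Sigma_i$ be the set of places of $F_1$ prime to $p$ at which the generic point of $Y_i$ ramifies.

After enlarging $E$, choose a strongly irreducible $\cO$-valued point $\rho_i$ of $Y_i$ which ramifies at all of $\Sigma_i$. Apply Proposition \ref{nbhd} to $\rho_1,\dots,\rho_s$, with $F'\supseteq F_1$, and put $\kn=\prod_i\kn_i$. Every closed point of $Y_i$ which is $p$-adically near enough to $\rho_i$ satisfies the hypotheses of part (2) of that proposition. So it is pro-modular of tame level $\kn$ over $F'$. These points are Zariski dense in $Y_i$.

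Let $S'$ consist of the places of $F'$ which lie above $S$ or divide $\kn$. Restriction to $G_{F'}$ gives a map $R^{\ps}_{F',S'}\to R^\square$. We have shown that the image of
\[\ker\big(R^{\ps}_{F',S'}\to\T(\kn)\big)\]
vanishes on a dense subset of each $Y_i$. Hence it vanishes at every point of each $Y_i$. This proves Theorem \ref{main}. \qed
\end{para}

\subsection{Proof of Theorem \ref{RT}}

\begin{para}
Apply Proposition \ref{nbhd} to a lattice in $\rho$, obtaining $F'$ and $\Sigma$. By \ref{image} and Chebotarev's theorem, we can choose $w_0\notin S_p\cup\Sigma$ such that the ratio of the eigenvalues of $\rho(\Frob_{w_0})$ is not $N(w_0)^{\pm1}$. Let $\kn$ be the resulting level, and put $S'=S_p\cup\Sigma\cup\{w_0\}$.

For $w\in\Sigma\cup\{w_0\}$ we have $H^2(G_w,\ad\rho\otimes E)=0$. So $\rho|_{G_w}$ is a smooth point of its local lifting space, which has dimension four there. At $w_0$, the unramified lifts form a four-dimensional family through this point. At $w\in\Sigma$, so do the ramified lifts with unipotent inertia.

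Hence every lift of $G_{F',S'}$ near enough to $\rho$ satisfies the hypotheses of Proposition \ref{nbhd}(2). Therefore the kernel of $R^{\ps}_{F',S'}\to\T(\kn)$ maps to nilpotent elements in the completed local ring of the lifting space at $\rho|_{G_{F'}}$. Since $\rho|_{G_{F'}}$ is absolutely irreducible, that ring is a power series ring over the completion of $(R^{\ps}_{F',S'})_\kp$. The theorem follows. \qed
\end{para}

\end{document}
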